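# The exact observation time for Grushin-type heat equations from general sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boulard, Hayat and Trélat computed the minimal time for heat observability on an almost-Riemannian surface when both sides of a thin collar around each singular circle are fully observed. We remove the collar hypothesis and settle the critical time. The observation set may be one-sided, disconnected, perforated or pinched, and it need not contain a loop around the circle. For the classical Grushin equation and the Grushin sphere, no smallness condition is needed. This answers questions of Duprez and Koenig.

## 1. Introduction

### Setting

Let $M$ be a compact connected surface with a smooth bracket-generating almost-Riemannian structure and a smooth positive density $\nu$. Let $\triangle\ge0$ be the operator of the horizontal Dirichlet form. We allow a smooth boundary disjoint from the singular set, with Dirichlet conditions. An open set $\omega$ *observes in time $T$* if
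$$\|e^{-T\triangle}u_0\|_{L^2(M)}^2\le C\int_0^T\|e^{-t\triangle}u_0\|^2_{L^2(\omega)}\,dt\qquad\text{for all }u_0\in L^2(M).\tag{1}$$
This is equivalent to null controllability from $\omega$ in time $T$.

As in [BHT], fix finitely many disjoint two-sided singular circles of rank one and step two, near which the structure and the density are real analytic. Let $Z$ be their union. By [BHT, Lemma 3.2], each circle has analytic *phase coordinates* $(r,\theta)$, with $\theta\in\mathbb R/\ell\mathbb Z$, in which it is $\{r=0\}$ and the Dirichlet form is
$$\int c\,(|u_r|^2+r^2|u_\theta|^2)\,d\nu,\qquad d\nu=\nu_0\,dr\,d\theta .$$
Here $c,\nu_0>0$ are analytic and $c(0,\theta)=1$. We call $\mathcal A=r^2/2$ the *height*, $\Phi=\theta+i\mathcal A$ the *phase*, and the curves $\theta=\mathrm{const}$ the *fibers*.

Put $G=\partial_r^2+r^2\partial_\theta^2$, $\mu=(c\nu_0)^{1/2}$, $a=1/c$ and $V=G\mu/\mu$. For $v=\mu u$, the heat equation becomes
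$$Gv=a\,\partial_tv+Vv,\qquad a(0,\theta)=1.\tag{2}$$

Call $H>0$ *admissible* if the coordinates exist near disjoint closed interior tubes $\{\mathcal A\le H\}$, and $a,V$ extend holomorphically near $\{r\in\mathbb R,\ r^2/2\le H,\ |\operatorname{Im}\theta|\le H\}$. Every small $H$ is admissible. Fix an admissible $H$ and define
$$\mathfrak m(\omega)=\sup_{\text{fibers }\Gamma}\ \min_{\Gamma\cap\overline\omega}\mathcal A,\qquad \min\varnothing=+\infty,$$
where $\Gamma$ runs over the fibers of all the tubes.

### Previous results

For $-\partial_x^2-x^2\partial_y^2$, a positive minimal time was discovered in [BCG] and computed for strips in [BMM, BDE]. Koenig [K] showed that a set missing a horizontal band never observes.

For more general sets, Duprez and Koenig [DK] proved the lower bound $\mathfrak m(\omega)$. They proved an upper bound when $\omega$ contains a neighbourhood of a *connected path* crossing all fibers. Dardé, Koenig and Royer [DKR] extended these bounds to $-\partial_x^2-q(x)^2\partial_y^2$. Section 4 of [DK] leaves open disconnected sets, pinched sets and sets with a cave. It also conjectures failure at the critical time for bands with continuous edges.

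Recent exact results treat spherical crowns [T] and product sets [HWY, V]. Failure at the critical time is known in such invariant geometries [BMM, T, HWY].

For coefficients depending on both variables, the best result is Theorem A of Boulard, Hayat and Trélat [BHT]. Assume that $\omega$ contains the singular points outside $Z$. Assume also that, in each tube, $\omega$ is exactly the complement of a collar $\{-\rho^-(\theta)\le r\le\rho^+(\theta)\}$, with both profiles continuous and sufficiently small. Then (1) fails for $T<\mathfrak m(\omega)$ and holds for $T>\mathfrak m(\omega)$. The critical time is left open. Their Corollary 1.4 allows holes, but it still requires full observed annuli on both sides, and its two bounds can differ.

### New results

**Definition.** An open set $\omega$ *covers the height $h$* if the following holds for every tube, every angle $\theta_0$ and each sign $\pm$. There are $\sigma_0,c_0,N>0$ and a continuous monotone function $r(\sigma)$ on $(0,\sigma_0]$, with $r(\sigma)^2/2\le h$, such that the disc of radius $c_0\sigma^N$ about $(r(\sigma),\theta_0\pm\sigma)$ lies in $\omega\setminus Z$. The set is *tame* if it covers every height $h\in(\mathfrak m(\omega),H)$.

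Subanalytic open sets, finite unions of Lipschitz domains and the collar complements of [BHT] are tame (Proposition 3).

**Theorem 1.** *There is $h_*\in(0,H)$, depending only on the tubes and their coefficients, such that the following holds for every open $\omega$.*

*(a) If $0<T\le\min(\mathfrak m(\omega),h_*)$, then $\omega$ does not observe in time $T$.*

*(b) If $\omega$ contains the singular points outside $Z$ and covers a height $h<H$, then it observes in every time $T>h$.*

*In particular, let $\omega$ be tame and contain the singular points outside $Z$. Whenever $\min(T,\mathfrak m(\omega))\le h_*$,*
$$\omega\text{ observes in time }T\iff T>\mathfrak m(\omega).$$

This contains Theorem A of [BHT] and decides its critical time. It also shows that finitely many disjoint discs near the circles can replace the observed annuli, provided their angular projections cover each circle.

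**Theorem 2.** *The same equivalence holds for all $T>0$ in the following cases.*

*(i) The operator is $-\partial_x^2-x^2\partial_y^2$ with Dirichlet conditions, on $(-1,1)\times\mathbb R/2\pi\mathbb Z$ or on $(-1,1)\times(0,\pi)$. The set $\omega$ is tame and*
$$\mathfrak m(\omega)=\sup_y\ \min\{x^2/2:(x,y)\in\overline\omega\}<1/2 .$$

*(ii) The operator is $-\frac1{\cos x}\partial_x(\cos x\,\partial_x)-\tan^2x\,\partial_y^2$ on the sphere, with $\mathcal A=-\log\cos x$. The set $\omega$ is any tame set, and $\mathfrak m(\omega)=+\infty$ is allowed.*

Here the definitions are read with $H=1/2$ and $H=\infty$, respectively. On the rectangle, tameness refers to the union of $\omega$ and its reflection under $y\mapsto-y$.

Part (i) resolves the three open geometries of [DK], for Lipschitz or subanalytic sets. It also proves their critical-time conjecture, since constant functions $r(\sigma)$ show that their bands are tame. Part (ii) treats sets that are not rotation invariant, a problem raised in [T]. We do not decide the borderline case $\mathfrak m=1/2$ in (i). For general coefficients, the lower bound retains a smallness constant, as in [BHT].

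### Method

The upper bound does not follow the Carleman and spectral-subspace method of [BHT]. We complexify the tube and propagate bounds for the positive-frequency part of the solution. Goursat problems along complex characteristics carry an observed bound around the branch point $r=0$, and hence to both sides of the circle. Near $r=0$, the equation is a transport system in the imaginary phase direction, with speeds $1,3,5,\dots$.

The use of complex characteristics goes back to Lewy and Vekua [Ve]. The linearizing coordinate in Lemma 9 comes from [BHT], and the final iteration is a telescoping argument in the spirit of [Mi]. The lower bound uses holomorphic trajectories and Runge's theorem, as in [K, DK, BHT], with a fractional singularity that reaches the critical time.

## 2. Tame sets

**Proposition 3.** *If $\omega\cap\{\mathcal A<h\}$ meets every fiber, then $\omega$ covers $h$. Moreover, $\omega$ is tame if it is subanalytic in the tubes, or if each of its points there is the vertex of an open sector of fixed radius and angle contained in $\omega$.*

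*Proof.* If the fiber $\theta_0$ meets $\omega\cap\{\mathcal A<h\}$, it does so off $Z$, and a constant $r(\sigma)$ works. This proves the first assertion.

Let $\mathfrak m(\omega)<h'<h<H$ and $\omega'=\omega\cap\{0<\mathcal A<h'\}$. The angular projection of $\omega'$ is dense. Thus there are $p_j\in\omega'$, with angles decreasing strictly to $\theta_0$, that converge to a point $p$ of the fiber $\theta_0$. The other sign is symmetric.

In the subanalytic case, the curve selection lemma gives a subanalytic arc in $\omega'\cap\{\theta>\theta_0\}$ ending at $p$. Near $p$ it is a monotone graph over $\sigma=\theta-\theta_0$. Its distance to the complement of $\omega'$ is a positive subanalytic function of $\sigma$, hence at least $c_0\sigma^N$.

In the sector case, shorten the sectors at $p_j$ so that they lie in $\{\mathcal A<h\}$. We may assume that the fiber $\theta_0$ misses $\omega\cap\{\mathcal A<h\}$. The sectors then lie in $\{\theta>\theta_0\}$. A subsequence converges to an open sector in $\omega\cap\{\theta>\theta_0\}$ with vertex $p$. An interior ray not contained in $Z$ works, with $N=1$. ∎

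**Remark.** Some regularity of $\omega$ is necessary. On the flat cylinder, add discs one at a time around a dense sequence of points, with total diameter less than $1$. By Theorem 1(a), at stage $j$ there is a solution with norm $1$ at time $h_*$ and observed norm less than $1/j$. Choose each new disc so small that all earlier strict inequalities persist. The union is dense, so $\mathfrak m=0$, but it does not observe in time $h_*$.

## 3. Preparation for the upper bound

We use three standard facts.

**(F1)** Let $\tilde\triangle$ be the Dirichlet Laplacian of a smooth Riemannian metric on $M$ with density $\nu$, and let $\omega_0\neq\varnothing$ be open. For $0<\delta\le1$,
$$\|e^{-\delta\tilde\triangle}y\|\le Ce^{C/\delta}\|e^{-t\tilde\triangle}y\|_{L^2((0,\delta)\times\omega_0)}.$$
See [LR, Mi]. The underlying spectral inequality with a density is in [BM, Theorem 1].

**(F2)** Let $\mathcal U\subset\mathbb C\times\mathbb C/\ell\mathbb Z$ be open and connected. Let $D\subset\mathcal U$ be a disc of real points and $K\subset\mathcal U$ a compact set. There is $\vartheta\in(0,1)$ such that every bounded holomorphic $F$ satisfies
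$$\sup_K|F|\le(\sup_D|F|)^\vartheta(\sup_{\mathcal U}|F|)^{1-\vartheta}.$$
This is the two-constants theorem in each variable, followed by a chain of three-ball inequalities.

**(F3)** The holomorphic functions on a rectangle that satisfy $|F(x+iy)|\le\exp(C|x-x_0|^{-N})$, for fixed $C,N,x_0$, are uniformly bounded on compact subsets. This is a case of Levinson's log log theorem [Le]; see the statement in [Lo, §1].

### 3.1. Smoothing in time

Assume the hypotheses of Theorem 1(b). Choose
$$h<h_1<h_2<b<B<\min(H,T),\qquad B<T'<T,\qquad t_1=T'-B .$$
By subellipticity, $\triangle$ has compact resolvent and smooth eigenfunctions. Let $u_0$ be a real finite sum of eigenfunctions with $\|e^{-t\triangle}u_0\|_{L^2((0,T)\times\omega)}\le1$. Take $\phi\ge0$ of Gevrey order $5/4$, supported in $(0,T-T')$, with integral $1$. Set
$$u(t)=\int\phi(\sigma)e^{-(t+\sigma)\triangle}u_0\,d\sigma .$$
This is a heat solution with $\|e^{-T\triangle}u_0\|\le\|u(T')\|$ and
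$$\|\partial_t^ku(t)\|_{L^2(\omega)}\le C^{k+1}k!^{5/4}\qquad(k\ge0,\ 0\le t\le T').\tag{3}$$
By homogeneity and density, it suffices to bound $\|u(T')\|$ independently of $u_0$.

Let $s\in[5/4,7/4)$; its value is fixed in Section 5. For $S\ge1$, say that $F$ is **$S$-controlled** on a set if
$$|\partial_t^kF|\le S\,C^{k+1}k!^s\qquad\text{there, for all }k\ge0 .$$
We use the same term with a norm in place of the modulus. Constants $C$ may change and may depend on $s$ and the fixed geometry. They never depend on $u_0$, $S$, $k$, the time interval, or the parameters $\delta,d$ below.

All functions below are finite sums of terms $e^{-\lambda t}F_\lambda$. Their $k$-th time derivatives therefore grow at most exponentially in $k$, at a rate depending on $u_0$.

**Lemma 4.** *Let $\varphi_k\ge0$ be continuous on $[0,x_0]$, with $\sup\varphi_k$ growing at most exponentially in $k$. Suppose $L\ge1$ and*
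$$\varphi_k(x)\le SL^kk!^s+Q\int_0^x(x-y)(\varphi_k+\varphi_{k+1})(y)\,dy .$$
*Then $\varphi_k\le2S(4L)^kk!^s\exp\big((16QLx_0^2)^{1/(2-s)}\big)$.*

*Proof.* Iterate the inequality. The remainder tends to zero by the growth assumption. Since $(k+j)!^s\le4^{k+j}k!^sj!^s$ and $(2j)!\ge j!^2$,
$$\varphi_k\le S\sum_{j\ge0}\frac{(2Qx_0^2)^j}{(2j)!}L^{k+j}(k+j)!^s\le S(4L)^kk!^s\sum_{j\ge0}2^{-j}\frac{(16QLx_0^2)^j}{j!^{2-s}} .$$
Finally, $y^j/j!^\beta\le\exp(y^{1/\beta})$ for $0<\beta\le1$. ∎

### 3.2. Holomorphic extension

Work in one tube, with $v=\mu u$. Write $F_n$, $n\in(2\pi/\ell)\mathbb Z$, for Fourier coefficients in $\theta$, and put
$$\|F\|_\alpha=\sum_ne^{\alpha|n|}|F_n| .$$
For $|\alpha|\le H$ we have $\|aF\|_\alpha\le\|a\|_H\|F\|_\alpha$. The norms $\|a(r)\|_H$ and $\|V(r)\|_H$ are bounded for $r$ in a complex neighbourhood of $[-\sqrt{2H},\sqrt{2H}]$.

**Lemma 5.** *Fix $\epsilon>0$. Let $r(\sigma)$ be a unit-speed polygonal path of bounded length in this neighbourhood. Suppose that $\alpha(\sigma)=\alpha_0-\int_0^\sigma(|r|+\epsilon)$ stays in $[-H,H]$. If $v,v_r,v_\theta$ have finite $\|\cdot\|_{\alpha_0}$ norms at $r(0)$, then (2) has a unique solution along the path with these Cauchy data and with $\|v\|_{\alpha(\sigma)}$ bounded. If the data are $S$-controlled, so is the solution, in these norms.*

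*Proof.* For a solution of $y''=n^2r^2y$, put $e=|y'|+(1+|n|(|r|+\epsilon))|y|$. Then
$$|de/d\sigma|\le\big(|n|(|r|+\epsilon)+1+1/\epsilon\big)e .$$
So $e$, weighted by $\exp(\alpha(\sigma)|n|)$, grows by at most a constant factor. If $y=0$ and $y'=1$ at $\sigma'$, integrating the bound for $y'$ gives
$$|y(\sigma)|\le C(\sigma-\sigma')\exp\big(|n|(\alpha(\sigma')-\alpha(\sigma))\big).$$
Duhamel's formula, with source $a\partial_tv+Vv$, is therefore a Volterra equation with kernel $O(\sigma-\sigma')$ in the stated norms. Picard iteration gives existence and uniqueness for each time exponential. Lemma 4, applied to $\|\partial_t^kv(r(\sigma))\|_{\alpha(\sigma)}$, gives the bound. ∎

**Lemma 6.** *The function $v$ is holomorphic, with a locally uniformly and absolutely convergent Fourier series, on a neighbourhood $\mathcal W$ of*
$$\{(r,\theta):\ r\in\mathbb R,\ |\operatorname{Im}\theta|+r^2/2\le B\}.$$
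*This neighbourhood does not depend on $u_0$.*

*Proof.* It suffices to treat $Gv=(V-\lambda a)v$. We use an Agmon estimate. Choose $H_1<H$ and $\beta<1$ with $\beta H_1>B$, and put $\psi=\beta(H_1-r^2/2)_+$. Let $\chi(r)\ge0$ be a cutoff supported in $\{\mathcal A<H\}$ and equal to $1$ on $\{\mathcal A\le H_1\}$. Set
$$g_n=\chi e^{\psi\min(|n|,n_0)},\qquad W_n=g_nv_n .$$
Multiply the equation for $v_n$ by $g_n^2\bar v_n$, integrate and sum. Since $|\psi'|\le\beta|r|$ and $g_n\le e^{H|n-m|}g_m$,
$$\sum_n\int\big(|W_n'|^2+(1-\beta^2)n^2r^2|W_n|^2\big)dr\le C_\lambda\Big(\sum_n\|W_n\|_{L^2}^2+\|v\|_{L^2}^2\Big).$$
By the harmonic oscillator inequality, the left side is at least $\sqrt{1-\beta^2}\sum|n|\,\|W_n\|_{L^2}^2$. All but finitely many modes on the right can thus be absorbed. Hence $\sum\|W_n\|_{H^1}^2$ is bounded independently of $n_0$, and
$$|v_n(r)|=O(e^{-\psi(r)|n|})\qquad\text{on }\{\mathcal A\le H_1\}.$$

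The equation gives the same decay for $v_n''$, and interpolation on short intervals gives it for $v_n'$, with an arbitrarily small loss in the exponent. On $\{\mathcal A\le B\}$ we have $\psi\ge B-r^2/2+(\beta H_1-B)$.

Now apply Lemma 5 along the radii of a small disc about each real $r_0$ with $r_0^2/2\le B$. The Picard iterates are holomorphic in $r$. Their limit equals $v$ for real $r$, by uniqueness with $\alpha_0=0$. The radii and the margin in the strip width do not depend on $\lambda$. ∎

### 3.3. Positive frequencies

Let $\Pi$ be the Fourier multiplier equal to $1$, $1/2$, $0$ for $n>0$, $n=0$, $n<0$. Put $U=\Pi v$ and $U^*(r,\theta)=\overline{U(\bar r,\bar\theta)}$. Since $v$ is real on real points,
$$v=U+U^*,\qquad GU=a\partial_tU+VU+f,\qquad f=[\Pi,a]\partial_tv+[\Pi,V]v .\tag{4}$$
The commutators couple frequencies $m,n$ only when $mn\le0$, that is, when $|m-n|=|m|+|n|$. Hence, for each $r$,
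$$\|\partial_t^kf\|_H\le C\big(\|\partial_t^kv\|_{-H}+\|\partial_t^{k+1}v\|_{-H}\big).\tag{5}$$

Introduce the characteristic variables
$$z=\theta+ir^2/2,\qquad\zeta=\theta-ir^2/2,\qquad r^2=-i(z-\zeta).$$
At real points, $z=\Phi$ and $\zeta=\bar z$. Conjugation sends $(z,\zeta)$ to $(\bar\zeta,\bar z)$.

For $A,D\subset\mathbb C$, let $\langle A,D\rangle$ be the set of points with $z\in A$ and $\zeta\in D$, **including both values of $r$**. We use the universal cover in $\theta$; compactness is meant modulo the period. Define
$$\Lambda_\kappa(z)=\{\zeta:\ |\operatorname{Re}(\zeta-z)|\le\kappa,\ -b-\kappa\le\operatorname{Im}\zeta\le\operatorname{Im}z+\kappa\},$$
$$\mathcal X_\kappa=\bigcup_{0\le\operatorname{Im}z\le B+\kappa}\langle z,\Lambda_\kappa(z)\rangle .$$
As $\kappa\downarrow0$, these compact sets decrease to $\mathcal X_0$. On $\mathcal X_0$ the variable $r$ is real, $r^2\le B+b$, and $|\operatorname{Im}\theta|+r^2/2\le B$. Also, $\mathcal X_0$ contains the real tube $\{\mathcal A\le b\}$.

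Fix $\kappa>0$ so small that $\mathcal X:=\mathcal X_{3\kappa}$ and its conjugate lie in $\mathcal W$, and that Lemmas 7 and 9 below hold. These restrictions do not depend on $s$ or $u_0$. Put $\rho=\sqrt{\kappa/2}$.

## 4. Propagation of bounds

**Lemma 7 (the exterior).** *Let $0\le\tau<\tau'\le\min(1,T')$. Suppose that $v$ and $\nabla v$ are $S$-controlled on $[\tau,T']\times\{h_2\le\mathcal A\le b\}$, on both sides of every circle. Put $S'=Se^{C/(\tau'-\tau)}$. Then the following are $S'$-controlled for $t\in[\tau',T']$:*

- *$u$, in $L^2$ of the complement of the tubes $\{\mathcal A<b\}$;*
- *$f$, on $\mathcal X$;*
- *$U$, on $\mathcal X\cap\{\operatorname{Im}z\ge B\}$.*

*Proof.* Take a cutoff $\chi$ that vanishes near the tubes $\{\mathcal A\le h_2\}$ and near the other singular points. Let it equal $1$ outside the tubes $\{\mathcal A<b\}$ and a compact interior subset of $\omega$. Choose $\tilde\triangle$ as in (F1), equal to $\triangle$ near $\operatorname{supp}\chi$. Then
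$$(\partial_t+\tilde\triangle)(\chi u)=[\triangle,\chi]u .$$
The right side is $S$-controlled in $L^2$, by the hypothesis, (3) and interior elliptic estimates. The function $\chi u$ vanishes on a fixed open set. Apply Duhamel's formula and (F1) to each $\chi\partial_t^ku$ on $[t-(\tau'-\tau),t]$. Together with (3), this gives the first claim.

Let $H'=(b+B)/2$ and $R'=\sqrt{2H'}$. Since $\triangle u=-\partial_tu$, elliptic estimates control $v$ in $C^3$ near the circles $r=\pm R'$. Apply Lemma 5 with $\alpha_0=0$. Follow the real axis from the nearer of $\pm R'$, and then a short segment to $r$.

For $r\in[-R',R']$, the loss in $\alpha$ is $H'-r^2/2+O(\epsilon)$, and $H'<B$. So, for $r$ in a fixed complex neighbourhood of this interval, $v(r)$ is $S'$-controlled in $\|\cdot\|_\alpha$ with
$$\alpha=\operatorname{Re}(r^2)/2-B\ge-H .$$
For small $\kappa$, every point of $\mathcal X$ has $r$ in this neighbourhood and $|\operatorname{Im}\theta|\le H$. Then (5) controls $f$. Finally, $\operatorname{Im}z\ge B$ means $\operatorname{Im}\theta\ge-\alpha$, and there $|\partial_t^kU|\le\|\partial_t^kv\|_\alpha$. ∎

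In the next three lemmas, statements about $U$ assume that $f$ is $S$-controlled on $\mathcal X$ at the times considered.

**Lemma 8 (characteristic squares).** *Let $\gamma_1,\gamma_2:[0,1]\to\mathbb C$ be constant-speed paths of bounded length, at distance at least $\delta\in(0,1]$ from each other. Choose a continuous branch of $r$ on the square $(z,\zeta)=(\gamma_1(\sigma),\gamma_2(\sigma'))$, and suppose its points lie in $\mathcal X$.*

*(i) If $U$ is $S$-controlled on the sides $\sigma=0$ and $\sigma'=0$, then it is $S\exp(C\delta^{-C})$-controlled on the square.*

*(ii) If $v$ and $\nabla v$ are $S$-controlled on the diagonal, then $v$ is $S\exp(C\delta^{-C})$-controlled on the square.*

*In both cases the time interval is unchanged.*

*Proof.* We have $G=4r^2\partial_z\partial_\zeta+i(\partial_z-\partial_\zeta)$. For $W=r^{1/2}U$, equation (4) becomes
$$4r^2W_{z\zeta}=\Big(a\partial_t+V-\frac3{4r^2}\Big)W+r^{1/2}f .$$
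On the square, $\partial_\sigma\partial_{\sigma'}W=\gamma_1'\gamma_2'W_{z\zeta}$. Fix $t$ and integrate over $[0,\sigma]\times[0,\sigma']$. The functions
$$\varphi_k(x)=\max_{\sigma+\sigma'=x}|\partial_t^kW|$$
then satisfy the hypothesis of Lemma 4, with $Q\le C\delta^{-2}$ and with $S$ replaced by $CS\delta^{-C}$. This proves (i).

For (ii), use $W=r^{1/2}v$, which satisfies the same equation with $f=0$. Integrate over the triangle between $(\sigma,\sigma')$ and the diagonal. The boundary terms involve only $W$ and $W_z$ on the diagonal. Apply Lemma 4 to the maxima over $|\sigma-\sigma'|=x$. ∎

**Lemma 9 (vertical steps).** *There is $\eta>0$, independent of $s$, with the following property. Suppose $U$ is $S$-controlled on $[t_a,t_b]\times\{z=z_1,\ |r|\le\rho\}$. For $0\le y\le\eta$, it is then $S$-controlled on*
$$[t_a,t_b-y]\times\{z=z_1+iy,\ |r|\le\rho/2\}$$
*and on*
$$[t_a+y,t_b]\times\{z=z_1-iy,\ |r|\le\rho/2\},$$
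*as long as $\operatorname{Im}z$ stays in $[0,B]$.*

*Proof.* In the coordinates $(r,z)$,
$$G=\partial_r^2+i(2r\partial_r+1)\partial_z .$$
At fixed $z$, put
$$g=\exp\int_0^r\frac{a(r',z)-1}{2r'}\,dr',\qquad w=rg^2.\tag{6}$$
These are holomorphic because $a(0,z)=1$, and $(2r\partial_r+1)(gF)=ag(2w\partial_w+1)F$. In the coordinates $(w,z)$, the function $Y=U/g$ therefore satisfies
$$\partial_tY-i(2w\partial_w+1)\partial_zY=R:=d_2Y_{ww}+d_1Y_w+d_0Y-f/(ag),$$
with fixed holomorphic coefficients $d_0,d_1,d_2$.

We have $w=r+O(r^2)$ uniformly. For small $\kappa$, the disc $|r|\le\rho/2$ lies in $|w|\le0.6\rho$, and the disc $|w|\le0.9\rho$ lies in $|r|\le\rho$.

The equation commutes with $\partial_t$. Replace $Y,f$ by their $k$-th time derivatives and write $S_k=SC^{k+1}k!^s$. Expand $Y=\sum Y_jw^j$ and $R=\sum R_jw^j$. On $z=z_1\pm iy$,
$$\big(\partial_t\mp(2j+1)\partial_y\big)Y_j=R_j .$$
Let $I_y$ be the time interval in the statement. All speeds are at least $1$, so the characteristic from a point of $I_y\times\{y\}$ back to $y=0$ passes through $I_{y'}$ at each level $y'$. Hence, on $I_y$,
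$$|Y_j|\le m_j(y):=\sup_{I_0}|Y_j(\cdot,0)|+\frac1{2j+1}\int_0^y\sup_{I_{y'}}|R_j(\cdot,y')|\,dy' .$$

The coefficient $Y_l$ occurs in $R_j$ only if $l\le j+2$, and then $l(l-1)/(2j+1)\le l$. Consequently, for $0.6\rho\le\varrho\le0.8\rho$,
$$\sum_jm_j'\varrho^j\le C_0\sum_j(j+1)m_j\varrho^j+CS_k .$$
The constant $C_0$ depends only on $\rho$ and $d_0,d_1,d_2$. The series converge because $Y$ is holomorphic on the larger disc.

We now shrink the radius, as in Ovsyannikov's argument. Put $\varrho(y)=0.8\rho e^{-C_0y}$ and $\mathcal N(y)=\sum m_j(y)\varrho(y)^j$. Then $\mathcal N(0)\le CS_k$ and $\mathcal N'\le C_0\mathcal N+CS_k$. Gronwall's lemma concludes the proof once $0.8e^{-C_0\eta}\ge0.6$. ∎

Decrease $\eta$ so that $\eta\le\kappa/24$ and $b+2\eta\le B$.

**Lemma 10 (restoring the domain).** *Let $\gamma$ be a path of length at most $\eta$ starting at $z_1$, in $\{0\le\operatorname{Im}z\le B\}$. Let $D$ be $\Lambda_\kappa(z_1)$ or $\Lambda_{2\kappa}(z_1)$. If $U$ is $S$-controlled on $\langle z_1,D\rangle$ and on $\{z\in\gamma,\ |r|\le\rho/2\}$, then it is $S$-controlled on $\langle\gamma,D\rangle$ at the same times.*

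*Proof.* Note that $\langle\gamma,D\rangle\subset\mathcal X$. If $|\zeta-z_1|\le2\eta$, then $|r|^2\le3\eta\le\rho^2/4$ and the bound is given. For any other $\zeta\in D$, take the radial segment from the circle of radius $2\eta$ about $z_1$ to $\zeta$. Apply Lemma 8(i) to $\gamma$ and this segment, with $\delta=\eta$ and with each branch of $r$. ∎

## 5. Proof of Theorem 1(b)

We make the following choices in each tube. By compactness, finitely many curves from the definition of covering account for all angles outside a finite set $E$. Cut them into finitely many pieces whose images under $\Phi$ have length at most $\eta$. Call the end of each piece with the larger $\sigma$ a *base point*. Then:

**(P)** Every fiber $\theta\notin E$ is reached from a base point by a path in $\{\mathcal A\le h\}$, of $\Phi$-length at most $\eta$, whose $d$-neighbourhood lies in $\omega\setminus Z$. Here $d=c_1\operatorname{dist}(\theta,E)^N$, with fixed $c_1,N>0$.

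We also call the image $z_0=\Phi(p_0)$ of a base point $p_0$ a base point. Choose an open disc $D_{z_0}$ about $z_0$, of radius at most $\eta$. Take it so small that its closure is the image of a compact neighbourhood of $p_0$ in $\omega\cap\{0<\mathcal A<h_1\}$. Define
$$\Omega=\{\operatorname{Im}z>h_1\}\cup\bigcup_{z_0}\big(D_{z_0}+i[0,\infty)\big),$$
$$\mathcal U=\{z\in\Omega,\ \operatorname{Im}z<B+\kappa,\ \zeta\in\operatorname{int}\Lambda_{2\kappa}(z)\}\subset\mathcal X .$$
The open set $\mathcal U$ is connected, because its base is connected and its slices at fixed $z$ are star-shaped about $r=0$.

Let $K$ be the union of the sets $\langle z,\Lambda_\kappa(z)\rangle$, where $z$ ranges over the strip $h_2\le\operatorname{Im}z\le B$ and over the vertical segments from the base points to height $B$. This is a compact subset of $\mathcal U$. Set
$$X(\tau)=1+\sup\big\{|\partial_t^kU(t,p)|/k!^{7/4}:\ k\ge0,\ \tau\le t\le T',\ p\in\mathcal U\big\},$$
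with the supremum taken over all tubes. By Lemma 6, $X(0)<\infty$.

Put $\tau_*=\min(1,t_1/2)$. We shall find $\vartheta\in(0,1)$, independent of $u_0$, such that
$$X(\tau')\le Ce^{C/(\tau'-\tau)}X(\tau)^{1-\vartheta}\qquad(0\le\tau<\tau'\le\tau_*).\tag{7}$$

**Step 1: interpolation.** Take a base point $p_0$. Consider a small real disc about $p_0$, the fiber from $p_0$ outward to height $b$, and the annulus $\{h_2\le\mathcal A\le b\}$ on that side. Their union lies in one component of $\mathcal U\cap\mathcal U^*$, where $\mathcal U^*$ is the conjugate set.

For $t\in[\tau,T']$, we have $|\partial_t^kv|\le2X(\tau)k!^{7/4}$ on this component, by (4). On the disc, (3) and elliptic estimates give $|\partial_t^kv|\le C^{k+1}k!^{5/4}$.

Apply (F2) to $\partial_t^kv$ on a compact complex neighbourhood of the annulus. The resulting interpolated bound holds in $C^1$ on the annulus, so it also holds there for $\partial_t^kU=\Pi\partial_t^kv$. Apply (F2) again, now to $\partial_t^kU$ in $\mathcal U$. For some $\vartheta\in(0,1)$, common to all tubes, we obtain
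$$|\partial_t^kU|\le C^{k+1}X(\tau)^{1-\vartheta}k!^{7/4-\vartheta/2}\qquad\text{near }K .$$
Fix $s=7/4-\vartheta/2$ and put $S=X(\tau)^{1-\vartheta}$. None of the geometric choices depended on $s$, so this is not circular.

**Step 2: the exterior.** The set $K$ contains both real annuli $\{h_2\le\mathcal A\le b\}$, and $v=2\operatorname{Re}U$ there. Hence Lemma 7 applies, with $S'=Se^{C/(\tau'-\tau)}$. In particular, $f$ is $S'$-controlled on $[\tau',T']\times\mathcal X$.

**Step 3: using the observation.** Let $p$ be a path in $\{\mathcal A\le h_1\}$ starting at a base point $p_0$. Suppose that $\gamma=\Phi\circ p$ has length at most $\eta$, and that the $d$-neighbourhood of $p$ lies in $\omega\setminus Z$, with $d$ small. Write $S_d=S'\exp(Cd^{-C})$. We claim that
$$U\text{ is }S_d\text{-controlled on }[\tau',T']\times\langle\gamma,\Lambda_\kappa(z_0)\rangle .\tag{8}$$

Along $p$ we have $|r|\ge d$. Rescaling $r$ by $d$ and $\theta$ by $|r|d$ makes $G$ uniformly elliptic near each point of $p$. So (2) and (3) show that $v$ and $\nabla v$ are $d^{-C}$-controlled on $p$.

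The path $p$ is the diagonal of the square $(\gamma,\bar\gamma)$, and these two paths are at distance at least $d^2$. By Lemma 8(ii), $v$ is $S_d$-controlled on the side $\{z\in\gamma,\ \zeta=\bar z_0\}$ of this square.

The conjugates of the points of this side have $z=z_0$ and $\zeta\in\bar\gamma$. They therefore belong to $K$, and Step 1 controls $U^*$ on the side. Hence $U=v-U^*$ is $S_d$-controlled there.

Now let $\gamma_2$ go vertically down from $\bar z_0$ to $\partial\Lambda_\kappa(z_0)$, and then twice around this boundary. Its distance from $\gamma$ is at least $\min(\operatorname{Im}z_0,\kappa/2)$. One initial side of the square $(\gamma,\gamma_2)$ has just been controlled, and the other lies in $K$. So Lemma 8(i) controls $U$ on this square.

One turn of $\zeta$ around $z$ changes the sign of $r$. The square thus contains all of $\langle\gamma,\partial\Lambda_\kappa(z_0)\rangle$. The maximum principle in $r$, at fixed $z$, gives (8).

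**Step 4: moving up.** We extend (8) to
$$[\tau',T'-y]\times\langle\gamma+iy,\Lambda_\kappa(z_0+iy)\rangle,\qquad0\le y\le b+\eta-\operatorname{Im}z_0 ,$$
in a bounded number of steps of length at most $\eta$. At each stage the controlled set contains $\{z\in\gamma+iy,\ |r|\le\rho\}$, since $\rho^2+\eta\le\kappa$. Lemma 9 gives control for $|r|\le\rho/2$ at the next stage. Lemma 10 then restores the full set, using the bound on $K$ above $z_0$.

Since $y\le B$, it follows that $U$ is $S_d$-controlled for $t\in[\tau',t_1]$ and $|r|\le\rho$, at all $z$ from the endpoint of $\gamma$ vertically up to height $b$.

Apply this first to the radii of the discs $D_{z_0}$, for which $d$ is fixed. Apply it next to the paths in (P). In the strip $h<\operatorname{Im}z<b$, these give
$$|\partial_t^kU|\le S'C^{k+1}k!^s\exp\big(C\operatorname{dist}(\operatorname{Re}z,E)^{-C}\big).$$
For fixed $t,k,r$, fact (F3) removes the last factor on $h_1\le\operatorname{Im}z\le h_2$. The strip $h_2\le\operatorname{Im}z\le B$ is covered by $K$. Altogether,
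$$U\text{ is }S'\text{-controlled on }[\tau',t_1]\times\{z\in\Omega,\ \operatorname{Im}z\le B,\ |r|\le\rho\}.\tag{9}$$

**Step 5: moving down.** Let $z\in\Omega$ with $\operatorname{Im}z\le B$. The vertical segment from $z$ to height $B$ lies in $\Omega$. At its top point $z_1$, Step 2 shows that $U$ is $S'$-controlled on
$$[\tau',T']\times\langle z_1,\Lambda_{2\kappa}(z_1)\rangle .$$

Suppose this holds at some point $z_1$ of the segment, and descend by $y\le\min(\eta,t_1/2)$. Along this step, Lemma 9 gives control for $|r|\le\rho/2$ and $t\in[\tau'+y,T']$. Since $\tau'+y\le t_1$, (9) supplies the missing times. Lemma 10 and the inclusion $\Lambda_{2\kappa}(z_1-iy)\subset\Lambda_{2\kappa}(z_1)$ give the same property at $z_1-iy$.

After a bounded number of steps we reach $z$. The part of $\mathcal U$ above height $B$ is covered by Step 2. Thus $U$ is $S'$-controlled on $[\tau',T']\times\mathcal U$. Since $s<7/4$, we have $C^{k+1}k!^s\le C'k!^{7/4}$ for all $k$, and (7) follows.

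**Step 6: conclusion.** With $\tau_j=\tau_*/(j+1)$, inequality (7) gives
$$\log X(\tau_j)\le Cj^2+(1-\vartheta)\log X(\tau_{j+1})\qquad(j\ge1).$$
Since $1\le X(\tau_j)\le X(0)<\infty$, iteration yields
$$\log X(\tau_*/2)\le C\sum_{j\ge1}j^2(1-\vartheta)^{j-1}.$$
This bound does not depend on $u_0$. So Step 2, with $\tau=\tau_*/2$ and $\tau'=\tau_*$, holds with $S'\le C$.

Finally, descend from height $B$ to height $0$ on every vertical line, using only Lemmas 9 and 10. This bounds $U$ on $\langle z,\Lambda_{2\kappa}(z)\rangle$ for
$$\tau_*+B-\operatorname{Im}z\le t\le T'.$$
Because $\tau_*+B\le T'$, the function $U(T')$ is bounded on $\mathcal X_0$. Hence $v(T')=2\operatorname{Re}U(T')$ is bounded on the real tubes $\{\mathcal A\le b\}$. Lemma 7 bounds $u(T')$ in $L^2$ outside them. Therefore $\|u(T')\|\le C$. ∎

## 6. Proof of Theorem 1(a)

We use a local progressing-wave expansion of Hadamard type; a periodic analogue is in [BHT, §4.1]. In the coordinates $(r,z)$, put $P=G-V$ and $\mathcal L=2r\partial_r+1-a$. For holomorphic $A(r,z)$ and $F$,
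$$(P-a\partial_t)\big(A\,F(z+it)\big)=(PA)F+i(\mathcal LA)F' .\tag{10}$$

**Lemma 11.** *There are $R_0,C_1>0$ such that, for every real $\theta_0$, there are holomorphic functions $A_k$ on $\{|r|,|z-\theta_0|\le R_0\}$ with*
$$\mathcal LA_0=0,\qquad PA_k+i\mathcal LA_{k+1}=0,\qquad|A_0|\ge1/C_1,\qquad\|A_k\|_{C^2}\le C_1^{k+1}k! .$$

*Proof.* Write $A_k=g\beta_k$, with $g$ from (6). Then $g^{-1}\mathcal Lg=2r\partial_r$ and
$$\tilde P:=g^{-1}Pg=\partial_r^2+i(2r\partial_r+a)\partial_z+e_1\partial_r+e_0 ,$$
with holomorphic $e_0,e_1$. Let $J(\sum_jF_jr^j)=\sum_{j\ge1}F_jr^j/j$.

Let $\beta_0(z)$ solve $i\beta_0'+e_0(0,z)\beta_0=0$ with $\beta_0(\theta_0)=1$. Given $\beta_k$, put $\varphi=\frac i2J\tilde P\beta_k$ and $\beta_{k+1}=\varphi+\psi(z)$, where
$$i\psi'+e_0(0,z)\psi=-(\varphi_{rr}+e_1\varphi_r)(0,z),\qquad\psi(\theta_0)=0 .$$
Each $\tilde P\beta_k$ then vanishes at $r=0$, so the transport equations hold.

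Write $\beta_{jl}$ for Taylor coefficients in $(r,z-\theta_0)$, and set $|\beta|_\varrho=\sum|\beta_{jl}|\varrho^{j+l}$. Take $R_0$ small and $2R_0\le\varrho'<\varrho\le3R_0$. The division by $j$ in $J$ reduces the contribution of each second-order term of $\tilde P$ to a factor $O(1+j+l)$. The map $\varphi\mapsto\psi$ is bounded in these norms. Hence
$$|\beta_{k+1}|_{\varrho'}\le C(\varrho-\varrho')^{-1}|\beta_k|_\varrho .$$
Dividing $[2R_0,3R_0]$ into $k$ equal parts gives $|\beta_k|_{2R_0}\le C(Ck)^k$. Cauchy's estimates finish the proof, uniformly in $\theta_0$. ∎

Choose $h_*\le1/(10C_1)$ so small that every box
$$\mathcal B=\{|\theta-\theta_0|\le3h_*,\ \mathcal A\le3h_*\}$$
embeds in its tube and lies in the domain of Lemma 11. Let $\chi$ be a translate of a fixed cutoff supported in $\mathcal B$, equal to $1$ on $\{|\theta-\theta_0|\le2h_*,\ \mathcal A\le2h_*\}$. Put $\xi=\Phi+it$ and $\xi_*=\theta_0+2ih_*$. Then $|\xi-\xi_*|\le5h_*$ on $[0,h_*]\times\mathcal B$.

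For $F$ holomorphic on a domain star-shaped about $\xi_*$, set
$$v_F=A_0F(\xi)+\sum_{k\ge1}A_k\int_{\xi_*}^\xi\frac{(\xi-\xi')^{k-1}}{(k-1)!}F(\xi')\,d\xi' .$$
The series converges, and $v_F$ solves (2) by (10). With $I_F(\xi)=\int_{[\xi_*,\xi]}|F|\,|d\xi'|$,
$$|v_F-A_0F|\le CI_F,\qquad|\nabla v_F|\le C(|F'|+|F|+I_F).\tag{11}$$

Suppose that (1) holds for some $0<T\le\min(\mathfrak m(\omega),h_*)$. For a polynomial $F$, compare $\chi v_F/\mu$ with the heat solution having the same initial value. Duhamel's formula and (1) give
$$\|\chi v_F(T)\|_{L^2}\le C\Big(\|\chi v_F\|_{L^2((0,T)\times\omega)}+\sup_{[0,T]\times\operatorname{supp}\nabla\chi}(|v_F|+|\nabla v_F|)\Big),\tag{12}$$
with $C$ independent of $F$ and $\theta_0$.

Let $0<\epsilon<T$. Since $T-\epsilon<\mathfrak m(\omega)$, there are a tube and an angle $\theta_0$ such that $\overline\omega$ misses $\{\theta=\theta_0,\ \mathcal A\le T-\epsilon\}$. Put
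$$\xi_0=\theta_0+i(T-\epsilon),\qquad F(\xi)=(\xi-\xi_0)^{-7/8},$$
on the plane slit along $\xi_0-i[0,\infty)$. This domain is star-shaped about $\xi_*$.

The values of $\xi$ in (12) lie in a compact subset of the slit plane. At time $T$ this holds because $\operatorname{Im}\xi\ge T$. On $\overline\omega\cap\mathcal B$ it holds by the choice of $\theta_0$. On $\operatorname{supp}\nabla\chi$, the distance from $\xi$ to the slit is at least $h_*$. By Runge's theorem and (11), inequality (12) therefore holds for this $F$.

Its right side is bounded independently of $\epsilon$. Indeed, $I_F\le C$ because $7/8<1$, and $F,F'$ are bounded on $\operatorname{supp}\nabla\chi$. Moreover,
$$\int_0^T\!\!\int_{\mathcal B}|\xi-\xi_0|^{-7/4}\,dr\,d\theta\,dt\le C,$$
as one sees by integrating first in $(\theta,t)$ and using $7/4<2$.

On the left side, restrict to $\{|\theta-\theta_0|\le\epsilon,\ \mathcal A\le\epsilon\}$. This set has area comparable to $\epsilon^{3/2}$, and $|\xi-\xi_0|\le3\epsilon$ on it at time $T$. Hence
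$$\|\chi v_F(T)\|_{L^2}\ge C^{-1}\epsilon^{-1/8}-C .$$
Letting $\epsilon\to0$ contradicts (12). This proves (a), and the last assertion of Theorem 1 follows from (a) and (b). ∎

## 7. Proof of Theorem 2

On the cylinder, $r=x$ and every $H<1/2$ is admissible. On the sphere, take $r=\operatorname{sgn}(x)\sqrt{-2\log\cos x}$ and $\theta=y$. Then $c=r_x^2$, and $a,V$ are real analytic functions of $r\in\mathbb R$ alone. So every $H$ is admissible. Theorem 1(b) gives observability for $T>\mathfrak m(\omega)$ in both cases. The rectangle follows by odd reflection in $y$.

Now let $0<T\le\mathfrak m(\omega)$. In both models, direct differentiation shows that $F(\Phi+it)$ solves the heat equation for every holomorphic $F$. Choose a cutoff $\chi(x)$, supported away from the boundary or the poles, equal to $1$ near $\{\mathcal A\le T\}$. With $\xi_0$ as in Section 6, take
$$F(\xi)=\big(1-e^{i(\xi-\xi_0)}\big)^{-7/8}-1 .$$
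As a function of $e^{i(\xi-\xi_0)}$, this is a locally uniform limit on $\mathbb C\setminus[1,\infty)$ of polynomials vanishing at $0$. So (1) would imply (12) for $F(\Phi+it)$. The same estimates as before bound the right side uniformly in $\epsilon$, while the left side tends to infinity.

For the rectangle, carry out this construction for the doubled set and take the odd part in $y$. The bounds on the right side persist by symmetry. The function $\chi F(\Phi+iT)$ has only positive frequencies, so its odd part has exactly half its squared norm. The contradiction is therefore unchanged. ∎
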